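\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=2em}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{Im}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\bS}{\mathbf S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
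\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\tW}{\widetilde W}

\title{S-duality for reductive groups on ALE spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quotient singularity $\CC^2/\Gamma$, every resolution $X$, and every connected complex reductive group $G$, we prove that $\tau\mapsto-1/\tau$ carries the Vafa--Witten series of framed $G^\vee$-bundles on $X$ to those of framed $G$-bundles. The holonomy at infinity is arbitrary. The transition matrix is independent of $X$, block triangular, and holomorphic on the cut plane. Its diagonal blocks are constant up to a power of $\tau$, and its other entries are built from Mordell integrals.

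In particular, we obtain the modular transformation law for Euler characteristics of affine Nakajima quiver varieties with any framing, and a uniform proof of the Kojima--Tachikawa counting conjecture.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $\Gamma\subset\mathrm U(2)$ be a finite group acting freely on $S^3$, such as any finite subgroup of $\mathrm{SU}(2)$. Let $G$ be a connected complex reductive group of rank $r$, with Langlands dual $G^\vee$. Put
\[
\mathscr R(G)=\Hom(\Gamma,G)/G,\qquad c(\rho)=r-\operatorname{rank}C_G(\rho).
\]
For $\Gamma\subset\mathrm{SU}(2)$, Kojima and Tachikawa~\cite{KT} conjectured that $|\mathscr R(G)|=|\mathscr R(G^\vee)|$ and asked for a uniform proof. Jin and Wang~\cite{JW} proved the conjecture, with graded and central refinements, by separate arguments for the cyclic, dihedral and polyhedral groups.

Behind this equality stands the S-duality conjecture of Vafa and Witten~\cite{VW}. On a four-manifold bounded by $S^3/\Gamma$, the generating series of Euler characteristics of instanton moduli spaces is a vector indexed by $\mathscr R(G)$. S-duality should relate the vectors for $G$ and $G^\vee$ by an invertible matrix. We prove this for the resolutions of $\CC^2/\Gamma$.

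Fix a maximal torus $T$, with cocharacter lattice $\Lambda$ and Weyl group $W$. Fix a $W$-invariant inner product on $V=\Lambda\otimes\RR$ that is rational on $\Lambda$. The character lattice is then $\Lambda^*\subset V$, and we use the same Euclidean space for $G^\vee$. Write $\kappa=\operatorname{vol}(V/\Lambda)$, $\ee(y)=e^{2\pi iy}$ and $q^k=\ee(k\tau)$.

Let $X\to\CC^2/\Gamma$ be a resolution with $\ell$ exceptional curves, all lying over the origin. Gluing it to $[(\PP^2\setminus0)/\Gamma]$ gives an orbifold $\overline X$ with boundary divisor $D_\infty=[\PP^1/\Gamma]$. A homomorphism $\rho\colon\Gamma\to G$ defines a flat bundle $\cV_\rho$ on $D_\infty$. A \emph{$\rho$-framed bundle} is a $G$-bundle on $\overline X$ whose restriction to $D_\infty$ is identified with $\cV_\rho$.

Such a bundle has a first Chern class $\gamma\in V^W\otimes H^2(X,\RR)$ and an instanton number $k$. The latter is the characteristic number that equals $-\frac12\sum(\lambda_i,\lambda_j)\,\gamma_i\cdot\gamma_j$ on a $T$-bundle with Chern class $\sum\lambda_j\otimes\gamma_j$. Let $\cM_\rho(X;k,\gamma)$ be the moduli space. Give $H^2(X,\RR)$ the negative of the intersection form, and set
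\[
Z^G_\rho(X;\tau,x)=\sum_{k,\gamma}\chi\bigl(\cM_\rho(X;k,\gamma)\bigr)\,q^k\,\ee((\gamma,x)),\qquad x\in V^W\otimes H^2(X,\CC).
\]

\begin{theorem}\label{thm:main}
These series converge for $\im\tau>0$. There is a canonical invertible matrix $\bS(\tau)$, indexed by $\mathscr R(G^\vee)\times\mathscr R(G)$, with the following properties.
\begin{enumerate}
\item For every resolution $X$ and every $\sigma\in\mathscr R(G^\vee)$,
\[
Z^{G^\vee}_\sigma\Bigl(X;-\frac1\tau,\frac x\tau\Bigr)=\Bigl(\kappa\,(\tau/i)^{r/2}\Bigr)^{\ell}\,\ee\Bigl(\frac{(x,x)}{2\tau}\Bigr)\sum_{\rho\in\mathscr R(G)}\bS_{\sigma\rho}(\tau)\,Z^G_\rho(X;\tau,x).
\]
\item We have $\bS_{\sigma\rho}=0$ if $c(\rho)>c(\sigma)$. The block with $c(\rho)=c(\sigma)=c$ is $(\tau/i)^{c/2}$ times a constant invertible matrix.
\item The matrix $\bS(\tau)$ extends holomorphically to $\CC\setminus(-\infty,0]$. Its entries are finite sums of the Mordell integrals \eqref{eq:mordell}, multiplied by constants and by powers of $\tau$ and $q$.
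\end{enumerate}
\end{theorem}

The matrix is characterized by a stronger identity, in which the bundles carry a surface operator (Theorem~\ref{thm:surface}). Its off-diagonal entries are already nonzero for $\mathrm{SL}_2$ on the $E_8$ surface (Section~\ref{sec:example}). Thus the law has the shape familiar from mock theta functions. Two consequences follow.

\begin{corollary}\label{cor:count}
For each $c$, the sets $\mathscr R(G)$ and $\mathscr R(G^\vee)$ contain equally many classes whose centralizer has rank $r-c$. In particular, $|\mathscr R(G)|=|\mathscr R(G^\vee)|$.
\end{corollary}

For $\Gamma\subset\mathrm{SU}(2)$ these equalities are due to Jin and Wang. Our proof makes no case distinction on $\Gamma$ or on the root system.

For the second consequence, take $\Gamma\subset\mathrm{SU}(2)$, the minimal resolution $X$, and $G=\mathrm{GL}_n$ with its standard inner product. The moduli spaces of $\rho$-framed torsion-free sheaves are the Nakajima quiver varieties of affine ADE type with framing $\rho$~\cite{N07}. Let $Z_\rho^{\mathrm{qv}}$ be the corresponding series, multiplied by $q^{-n(\ell+1)/24}$.

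\begin{corollary}\label{cor:quiver}
For every $n$-dimensional representation $\sigma$ of $\Gamma$,
\[
Z^{\mathrm{qv}}_\sigma(-1/\tau,x/\tau)=(\tau/i)^{-n/2}\,\ee\bigl((x,x)/2\tau\bigr)\sum_\rho\bS_{\sigma\rho}(\tau)\,Z^{\mathrm{qv}}_\rho(\tau,x).
\]
\end{corollary}

For general $G$ we do not compactify the moduli spaces. We also do not construct nonholomorphic completions, or reprove the graded and central refinements of~\cite{JW}.

\subsection{Physical context and earlier work}
Vafa and Witten~\cite[\S4]{VW} tested S-duality on ALE spaces for unitary groups. They used Nakajima's construction of affine Lie algebra modules in the cohomology of quiver varieties~\cite{N94}. For abelian holonomy the Euler characteristics give theta functions; see~\cite{BPSS} for cyclic $\Gamma$ and~\cite{GNS} for rank one. We know of no earlier transformation law for $Z^G_\rho$ with nonabelian holonomy, even for $G=\mathrm{GL}_2$.

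Kapranov~\cite{Kap} introduced, for general $G$, the series of bundles with a Borel reduction along a negative curve. He related it to Eisenstein series, proved its elliptic behavior, and conjectured that it is a Jacobi form in the cases where modularity is expected. Our series $\cZ_\rho$ is an orbifold version of his.

On compact rational surfaces, Vafa--Witten series lead to mock modular forms~\cite{VW,Man}. The modular transformations of Appell sums, with their Mordell integrals, are studied in~\cite{Zw,STT}. Continuation of the transition matrix to the cut plane is the defining feature of holomorphic quantum modularity~\cite{GZ}, and Park~\cite{Park} has proposed matrices of this kind as Langlands duality maps for skein modules.

\subsection{Proof outline}
Section~\ref{sec:line} treats bundles on the exceptional curve of an orbifold model of $X$. Section~\ref{sec:jacobi} defines a space $\cJ$ of meromorphic theta functions by conditions on their residues, and these conditions are symmetric in $G$ and $G^\vee$. Section~\ref{sec:eis} controls Eisenstein series through their Whittaker coefficients. Section~\ref{sec:instantons} shows that the series $\cZ_\rho$ form a basis of $\cJ$. The matrix $\bS$ compares the two bases obtained from $G$ and $G^\vee$ (Section~\ref{sec:matrix}). Section~\ref{sec:conclusion} passes to smooth resolutions.

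Several ideas are borrowed. Spaces defined by residue conditions occur in~\cite{FS,GKV}. The Whittaker calculation follows the methods of~\cite{FGV,BFGM}. Alternating polynomials of lowest degree, and the use of the Weyl denominator to compute their signs, come from~\cite[Theorem~16.1]{JW}. Lemma~\ref{lem:defect} extends an inequality in the proof of~\cite[Lemma~13.1]{JW}. No result of~\cite{JW} is assumed.

\section{Bundles on the exceptional curve}\label{sec:line}

\subsection{Conventions and finiteness}
Euler characteristics are additive, satisfy Fubini's theorem for constructible maps, and can be computed on the fixed locus of a torus. For a stack of finite type with unipotent stabilizers, we use the Euler characteristic of its set of points, which obeys the same additivity and Fubini rules~\cite{Joyce}.

On a projective orbifold surface, consider torsion-free sheaves framed by a semistable bundle of degree zero along a smooth big and nef divisor. Those with given Hilbert polynomial have a fine quasi-projective moduli space~\cite[Theorem~1.3]{BS}. If $G\subset\mathrm{GL}_n$, then $\mathrm{GL}_n/G$ is affine, so framed $G$-bundles form an affine scheme of finite type over such spaces.

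Only finitely many Hilbert polynomials occur with $k$ bounded above. Indeed, $k-\frac12(\gamma,\gamma)$ is a positive combination of the numbers $c_2(\mathcal A)$, where $\mathcal A$ runs over the adjoint bundles of the simple factors. Restriction to $D_\infty$ and Serre duality give $H^0(\mathcal A(-D_\infty))=H^2(\mathcal A(-D_\infty))=0$. Riemann--Roch then bounds each $c_2(\mathcal A)$ from below, and these numbers have bounded denominators. All of this applies equally to the orbifold models used below.

\subsection{The orbifold model}
Let $\mu_s\subset\Gamma$ be the subgroup of scalars, with generator $\zeta_s=\ee(1/s)$. Put $\bar\Gamma=\Gamma/\mu_s$ and $C=[\PP^1/\bar\Gamma]$. This is a projective line with at most three orbifold points. Choose distinct points $p_1,p_2,p_3$ that include them, with isotropy orders $m_i\ge1$. Their complement $C^\circ$ has Euler characteristic $-1$.

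The group $\Pic C$ is generated by the $p_i$, with relations $m_1p_1=m_2p_2=m_3p_3=:p$, and $K_C=p-\sum p_i$. The bundle $\cO(s)$ descends to
\[
\cL=\sum_ib_ip_i,\qquad d=\deg\cL=\sum_i b_i/m_i=s/|\bar\Gamma|.
\]
Let $X_0$ be the total space of $\cL^{-1}$. The complement of its zero section $C$ is the manifold $(\CC^2\setminus0)/\Gamma$, so $\gcd(b_i,m_i)=1$. We write $T$-bundles on $C$ additively, as elements of $\Lambda\otimes\Pic C$.

\subsection{Twisted bundles}
Let $\Phi\supset\Phi^+$ be the roots and a positive system. For $\xi\in\Lambda\otimes\mathbb Q$, put $H_\xi=C_G(\exp2\pi i\xi)^0$. Its roots are those that are integral on $\xi$. A pair $(L,\xi)$ is \emph{admissible} if $L$ is a Levi subgroup of $H_\xi$ containing $T$. We write $\Phi_L$, $W_L$, $Q_L$, $Q_L^\vee$ and $c_L$ for its roots, Weyl group, root lattice, coroot lattice and semisimple rank.

Let $C_n=[(\CC^2\setminus0)/(\Gamma\times\CC^*)]$, where $\CC^*$ acts with weight $n$. This is the $\mu_{ns}$-gerbe of $ns$th roots of $\cL$, and $C_1=D_\infty$. For sufficiently divisible $n$ it carries the $T$-bundle $\xi\otimes\cL$. An \emph{$(L,\xi)$-bundle} is an $L$-bundle on $C_n$ on which $\mu_{ns}$ acts by the same central elements as on $-\xi\otimes\cL$. The choice of $n$ is immaterial, and the adjoint and flag bundles descend to $C$. For example, $\cV_\rho$ is an $(L,\xi)$-bundle when
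\begin{equation}\label{eq:triple}
\rho(\Gamma)\subset L,\qquad\rho(\zeta_s)=\exp2\pi i\xi.
\end{equation}
If a Borel reduction of an $(L,\xi)$-bundle has $T$-bundle $\cF'$, then $\cF=\cF'+\xi\otimes\cL$ lies in $\Lambda\otimes\Pic C$. We call $\cF$ the \emph{class} of the reduction. A bundle is \emph{elliptic} if it is not induced from a proper Levi subgroup of $L$.

\begin{lemma}\label{lem:bundles}
\leavevmode
\begin{enumerate}
\item There are countably many $(L,\xi)$-bundles, and finitely many in any family of finite type. Each has a Borel reduction.
\item The elliptic ones are the twists of $\cV_\rho$ by $\mu\otimes\cL$, where $\mu\perp\Phi_L$, the triple $(L,\xi+\mu,\rho)$ satisfies \eqref{eq:triple}, and $C_L(\rho)^0=Z(L)^0$. The semisimple part of their adjoint bundle has no cohomology.
\item A connected component of the moduli stack contains at most one elliptic bundle. Two bundles lie in the same component if they have reductions whose classes agree modulo $Q_L^\vee\otimes p$.
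\end{enumerate}
\end{lemma}

\begin{proof}
Since $L$ is reductive, an equivariant bundle on $\CC^2\setminus0$ extends equivariantly to $\CC^2$. By smoothness and complete reducibility, a frame at the origin extends to an equivariant formal frame. Its coordinates are homogeneous, so it is algebraic. The bundle is therefore defined by a homomorphism $\rho$ and a commuting cocharacter, and there are countably many classes of such pairs. A partition of a complex variety into countably many constructible sets is finite. The flag bundle has a generic section by Steinberg's theorem, and the section extends by properness. This proves (1).

The bundle is elliptic exactly when the centralizer of the pair contains no noncentral torus. Its adjoint bundle is then trivial on $\PP^1$, with only central invariants. This proves (2). It also shows that an elliptic bundle is an open point of the moduli stack. The stack is smooth, so its components are irreducible and contain at most one open point. Finally, a bundle degenerates to the $T$-bundle of any reduction, and modifications by $Q_L^\vee\otimes p$ lie in the neutral component of the affine Grassmannian.
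\end{proof}

\begin{lemma}\label{lem:defect}
Let $\Psi$ be a root system of rank $c$, and let $\eta_1,\eta_2,\eta_3$ be coweights. Let $N_i$ be the number of $\alpha\in\Psi^+$ with $m_i\mid(\alpha,\eta_i)$. For the adjoint group of $\Psi$, the adjoint bundle of $\sum\eta_i\otimes p_i$ has Euler characteristic
\[
N_1+N_2+N_3-|\Psi^+|+c,
\]
and this number is nonnegative.
\end{lemma}

\begin{proof}
The line bundle $M=\sum n_ip_i$ has $\chi(M)=1+\sum\lfloor n_i/m_i\rfloor$. Hence $\chi(M)+\chi(M^{-1})=\#\{i:m_i\mid n_i\}-1$, and summing over $\Psi^+$ gives the formula. The negative of this number is the dimension of the moduli stack at the given point. A stack with countably many points has dimension at most zero.
\end{proof}

\section{Logarithmic theta functions}\label{sec:jacobi}

Fix $\tau$ with $\im\tau>0$.

\subsection{The double affine action}
Let $U_i=\CC[\Lambda/m_i\Lambda]$, with basis $\delta_\nu$, and let $U=U_1\otimes U_2\otimes U_3$. For a function $f=\sum f_\nu\delta_\nu\colon V_\CC\to U_i$, and for $w\in W$, $\beta\in\Lambda^*$ and $\lambda\in\Lambda$, define
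\begin{align*}
(wf)_{w\nu}(z)&=f_\nu(w^{-1}z),\\
(\sR_\beta f)_\nu(z)&=\ee\bigl(-(\beta,\nu)/m_i\bigr)f_\nu(z+\beta),\\
(\sT_\lambda f)_{\nu+b_i\lambda}(z)&=\ee\bigl(b_i(\lambda,z+\tau\lambda/2)/m_i\bigr)f_\nu(z+\tau\lambda).
\end{align*}
This is an action of $\tW=W\ltimes(\Lambda^*+\tau\Lambda)$ covering its affine action on $V_\CC$. The tensor product action is used on $U$-valued functions.

For $\nu\in\Lambda$, put $[\nu]_i=\ee((\nu,z)/m_i)\,\delta_\nu$. For $\cF=\sum\nu_i\otimes p_i$, put $[\cF]=\bigotimes_i[\nu_i]_i$. The monomials $[\cF]$ are well defined, linearly independent and fixed by all $\sR_\beta$. For a $U$-valued function $f$, write
\[
f^\xi(z)=q^{-d(\xi,\xi)/2}f(z+\tau\xi).
\]
Direct substitution gives
\begin{equation}\label{eq:shift}
\sT_\lambda w\,[\cF]^\xi=[w\cF+\lambda\otimes\cL]^{w\xi+\lambda}.
\end{equation}

The \emph{mirrors} are the complex hyperplanes
\[
H_{\alpha,n,j}=\{u+\tau v:\ u,v\in V,\ (\alpha^\vee,u)=n,\ (\alpha,v)=j\},\qquad\alpha\in\Phi,\quad n,j\in\ZZ.
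\]
The reflection $z\mapsto s_\alpha z+n\alpha+\tau j\alpha^\vee$ in such a mirror belongs to $\tW$. A \emph{flat} is a nonempty intersection of mirrors, with $V_\CC$ itself included. There are finitely many $\tW$-orbits of flats.

For an admissible pair, the \emph{$(L,\xi)$-mirrors} are the $H_{\alpha,n,-(\alpha,\xi)}$ with $\alpha\in\Phi_L$, and their intersections are the \emph{$(L,\xi)$-flats}. Since $L$ is a Levi subgroup of $H_\xi$, every mirror containing an $(L,\xi)$-flat is an $(L,\xi)$-mirror. When $z+\tau\xi$ is taken as the variable, these mirrors become $(\alpha^\vee,z)\in\ZZ$, and their reflections generate the affine Weyl group $W_L\ltimes Q_L$. In this variable $Q_L$ acts by the $\sR_\beta$, and $w\in W_L$ acts by
\begin{equation}\label{eq:star}
w\star\bigl(\varphi\,[\nu]_i\bigr)=(w\varphi)\,[w(\nu-b_i\xi)+b_i\xi]_i
\end{equation}
for scalar functions $\varphi$. This follows by computing $\sT_{\xi-w\xi}\,w$. Formula \eqref{eq:star} does not involve $\tau$.

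\subsection{Residues}
Let $Y$ be a flat of codimension $c$. The mirrors containing $Y$ determine a root system $\Phi_Y$ of rank $c$ and a finite reflection group $W_Y\subset\tW$. Let $\Delta_Y$ be the product of their equations, and write
\begin{equation}\label{eq:flat}
Y=u+\tau v+V_Y\otimes\CC,\qquad V_Y=\Phi_Y^\perp,\qquad u,v\in\RR\Phi_Y.
\end{equation}
Take $\xi=-v$, and let $\Phi_L$ consist of the roots in $\RR\Phi_Y$ that are integral on $\xi$. Then $Y$ is an $(L,\xi)$-flat and $c_L=c$. We call $(L,\xi)$ the \emph{pair of $Y$}.

The group $W_Y$ acts on the values $U_i$ of functions at a point of $Y$, by monomial matrices that do not depend on the point. It also acts on the normal space $\CC\Phi_Y$. A $U_i$-valued polynomial on $\CC\Phi_Y$ is \emph{alternating} if $W_Y$ acts on it by the determinant.

\begin{lemma}\label{lem:degree}
Let $P_i$ be nonzero homogeneous alternating polynomials with values in $U_i$, for $i=1,2,3$. Then $\sum\deg P_i\ge|\Phi_Y^+|-c$.
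\end{lemma}

\begin{proof}
Let $(L,\xi)$ be the pair of $Y$, and choose $\nu_i$ so that the $\delta_{\nu_i}$-component of $P_i$ is nonzero. Suppose that $\alpha\in\Phi_Y$ and $(\alpha,\nu_i-b_i\xi)=m_ij$ with $j\in\ZZ$. By \eqref{eq:star}, the corresponding reflection multiplies $[\nu_i]_i$ by $\ee(-j(\alpha^\vee,z))$, which is $1$ on the mirror. So it fixes $\delta_{\nu_i}$, and that component of $P_i$ is divisible by $\alpha$. Now apply Lemma~\ref{lem:defect} to the coweights $\nu_i-b_i\xi$ of $\Phi_Y$.
\end{proof}

Let $\cR_Y$ be the span of those fractions $P_1\otimes P_2\otimes P_3/\Delta_Y$ that have the least degree allowed by the lemma, namely $-c$. The group $W_Y$ acts trivially on $\cR_Y$. For $Y=V_\CC$ we have $\cR_Y=U$.

\begin{definition}
A meromorphic function $F\colon V_\CC\to U$ is \emph{logarithmic} if it is holomorphic off the mirrors and satisfies the following condition. For every flat $Y$ and every $y\in Y$ lying on no smaller flat, the limit
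\[
(\res_YF)(y)\colon\ n\longmapsto\lim_{t\to0}t^{\codim Y}F(y+tn)
\]
exists for generic $n\in\CC\Phi_Y$ and belongs to $\cR_Y$. Let $\cJ=\cJ_G(\tau)$ be the space of $\tW$-invariant logarithmic functions. Let $\cJ_{\le c}$ be the subspace on which all residues of codimension greater than $c$ vanish.
\end{definition}

\begin{lemma}\label{lem:holomorphic}
If $F\in\cJ_{\le c}$ and $\codim Y=c$, then $\res_YF$ is holomorphic on all of $Y$.
\end{lemma}

\begin{proof}
The poles of $F$ are simple, so the residue is holomorphic off the smaller flats. By Hartogs' theorem it remains to treat a general point of a flat $Y'\subset Y$ of codimension $c+1$. There $F=P/\Delta_{Y'}$ with $P$ holomorphic. Since $\res_{Y'}F=0$, the function $P$ vanishes to order at least $|\Phi_{Y'}^+|-c$ along $Y'$. Its normal Taylor coefficients of order $|\Phi_Y^+|-c$ along $Y$ therefore vanish on $Y'$ to order at least $|\Phi_{Y'}^+|-|\Phi_Y^+|$. This is the order of the denominator $(\Delta_{Y'}/\Delta_Y)|_Y$.
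\end{proof}

\subsection{The Fourier transform}
Objects for $G^\vee$ at the parameter $-1/\tau$ carry a superscript $\vee$. Choose $b_i'$ with $b_ib_i'\equiv1\pmod{m_i}$, and define $\sF_i\colon U_i^\vee\to U_i$ by
\[
\sF_i\delta_\beta=m_i^{-r/2}\sum_{\nu\in\Lambda/m_i\Lambda}\ee\bigl(b_i'(\beta,\nu)/m_i\bigr)\delta_\nu.
\]
Put $\sF=\bigotimes\sF_i$ and $(\cS F)(z)=\ee(-d(z,z)/2\tau)\,\sF F(z/\tau)$.

\begin{proposition}\label{prop:fourier}
The map $\cS$ is an isomorphism $\cJ_{G^\vee}(-1/\tau)\to\cJ_G(\tau)$. It identifies the subspaces $\cJ_{\le c}$ on the two sides.
\end{proposition}

\begin{proof}
The map is the tensor product of the invertible maps $(\cS_if)(z)=\ee(-b_i(z,z)/2m_i\tau)\,\sF_if(z/\tau)$. Substitution in the definitions gives
\[
\cS_iw=w\cS_i,\qquad\cS_i\sR^\vee_\lambda=\sT_\lambda\cS_i,\qquad\cS_i\sT^\vee_{-\beta}=\sR_\beta\cS_i.
\]
Since $(u+\tau v)/\tau=v+(-1/\tau)(-u)$, the map $z\mapsto z/\tau$ matches the mirrors. Evaluating the three identities on a flat $Y$ shows that each $\sF_i$ intertwines the actions of $W_Y$. Hence $\sF\cR^\vee_{Y/\tau}=\cR_Y$. Finally,
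\begin{equation}\label{eq:resS}
(\res_Y\cS F)(y)=\tau^{\codim Y}\ee\bigl(-d(y,y)/2\tau\bigr)\,\sF\,(\res_{Y/\tau}F)(y/\tau),
\end{equation}
so the conditions on residues correspond.
\end{proof}

\subsection{Whittaker functions and Poincar\'e series}
An \emph{exponential polynomial} is a finite sum of vector multiples of functions $\ee((\mu,z))$ with $\mu$ real. Fix an admissible pair $(L,\xi)$. Let $\varrho$ and $\varrho^\vee$ be the half-sums of the positive roots and coroots of $L$, and put
\[
D_L=\ee(-(\varrho^\vee,z))\prod_{\alpha\in\Phi_L^+}\bigl(1-\ee((\alpha^\vee,z))\bigr).
\]
Let $\cW'$ be the span of the functions $A_1\otimes A_2\otimes A_3/D_L$, where $A_i$ is a $U_i$-valued exponential polynomial that alternates under the action \eqref{eq:star} of $W_L\ltimes Q_L$. Let $\cW(L,\xi)$ be the subspace of $\cW'$ fixed by all $\sR_\beta$.

A \emph{Whittaker datum} consists of elements $\nu_i\in\Lambda$ and $\omega_i\in V$ such that the $\omega_i$ are integral on $\Phi_L$, their sum is $\varrho^\vee$, and each $\eta_i=m_i\omega_i-\nu_i+b_i\xi$ is strictly dominant for $L$. Its \emph{Whittaker function} is
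\begin{equation}\label{eq:whittaker}
\mathrm{Wh}=\prod_{\alpha\in\Phi_L^+}\bigl(1-\ee((\alpha^\vee,z))\bigr)^{-1}\ \bigotimes_{i=1}^3\ \sum_{w\in W_L}\det(w)\,[\nu_i+\eta_i-w\eta_i]_i .
\end{equation}
The \emph{top residues} of a function $E$ are the residues of $E^\xi$ along the $(L,\xi)$-flats of codimension $c_L$.

\begin{lemma}\label{lem:whittaker}
\leavevmode
\begin{enumerate}
\item The Whittaker functions span $\cW(L,\xi)$.
\item For $E\in\cW(L,\xi)$, the function $E^\xi$ is logarithmic. Its residues vanish except along $(L,\xi)$-flats.
\item Suppose given exponential polynomials $Y\to\cR_Y$ on the $(L,\xi)$-flats of codimension $c_L$, forming a family invariant under $W_L\ltimes\Lambda^*$. Then they are the top residues of an element of $\cW(L,\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $Q_L$-invariant exponential polynomials are spanned by the functions $\ee(-(\omega,z))[\nu]_i$ with $\omega$ integral on $\Phi_L$. The action \eqref{eq:star} replaces $\eta=m_i\omega-\nu+b_i\xi$ by $w\eta$. The antisymmetrization is
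\[
\ee(-(\omega,z))\sum_w\det(w)[\nu+\eta-w\eta]_i .
\]
It vanishes if $\eta$ is singular, and otherwise we may take $\eta$ dominant. The resulting elements of $\cW'$ are eigenvectors of $\sR_\beta$, with eigenvalue $\ee((\varrho^\vee-\sum\omega_i,\beta))$. Such an element is invariant when $\lambda=\varrho^\vee-\sum\omega_i$ lies in $\Lambda$. Replacing $(\omega_1,\nu_1)$ by $(\omega_1+\lambda,\nu_1+m_1\lambda)$ then gives \eqref{eq:whittaker}.

(2) Given a flat $Y$, let $Y'$ be the smallest $(L,\xi)$-flat containing it. The lowest normal Taylor term of each $A_i$ along $Y'$ is alternating. By Lemma~\ref{lem:degree}, the numerator vanishes to order at least $|\Phi_{Y'}^+|-\codim Y'$ along $Y'$, and hence along $Y$. The denominator vanishes to order exactly $|\Phi_{Y'}^+|$ along $Y$. So the residue is zero if $Y\ne Y'$, and lies in $\cR_Y$ if $Y=Y'$. This argument applies to all of $\cW'$.

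(3) The flats in question form finitely many orbits under $W_L\ltimes Q_L$. They correspond to finitely many points of the algebraic torus $\CC\Phi_L/Q_L$, and the stabilizer of $Y$ is $W_Y$. The $Q_L$-invariant exponential polynomials $\CC\Phi_L\to U_i$ are the sections of an algebraic vector bundle on this torus, so we can prescribe their jets at these points.

Prescribe the leading term $P_i$ at $Y$, prescribe vanishing to high order at the other points, and antisymmetrize over $W_L$. This gives $A_i$ with leading term $|W_Y|P_i$ at $Y$, vanishing to high order at the points outside the orbit of $Y$. We may also multiply by any scalar exponential polynomial on $V_Y$. Thus $\cW'$ maps onto the space of $W_L\ltimes Q_L$-invariant families. This map commutes with the $\sR_\beta$, and $\cW'$ is spanned by eigenvectors, so it is also surjective on invariants.
\end{proof}

For $E\in\cW(L,\xi)$, define the Poincar\'e series
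\[
\Theta(E^\xi)=\sum_{\lambda\in\Lambda,\ w\in W}\sT_\lambda w\,E^\xi.
\]
On a compact set, multiply it by the equations of the mirrors meeting that set. The inverse denominators are then uniformly bounded. The numerators have Gaussian decay in $\lambda$, because $d>0$. So the series converges locally uniformly, its residues may be taken termwise, and it belongs to $\cJ_{\le c_L}$.

\begin{proposition}\label{prop:span}
The functions $\Theta(E^\xi)$, for $(L,\xi)$ admissible and $E\in\cW(L,\xi)$, span $\cJ$.
\end{proposition}

\begin{proof}
We show that they span $\cJ_{\le c}$ modulo $\cJ_{\le c-1}$; note that $\cJ_{\le-1}=0$. Let $F\in\cJ_{\le c}$, and let $Y$ be a flat of codimension $c$, with pair $(L,\xi)$. By Lemma~\ref{lem:holomorphic}, $\phi=\res_YF$ is entire. It is invariant under $\sR_\beta$ for $\beta\in\Lambda^*\cap V_Y$, so it has a Fourier series with frequencies in a lattice of $V_Y$. For $\lambda\in\Lambda\cap V_Y$, the operator $\sT_\lambda$ fixes $\phi$ and shifts frequencies by $d\lambda$. Choosing one frequency in each of the finitely many orbits gives
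\[
\phi=\sum_{\lambda\in\Lambda\cap V_Y}\sT_\lambda\phi_0,
\]
where $\phi_0$ is an exponential polynomial invariant under $K=W_Y\times(\Lambda^*\cap V_Y)$.

By Lemma~\ref{lem:whittaker}(3), some $E\in\cW(L,\xi)$ has top residues $\sum g\phi_0$, the sum being over $g\in(W_L\ltimes\Lambda^*)/K$. The residues of $\Theta(E^\xi)$ in codimension $c$ are then $|W_L|\sum_{g\in\tW/K}g\phi_0$. The group $K\times\tau(\Lambda\cap V_Y)$ has finite index in the stabilizer of $Y$, and this stabilizer fixes $\phi$. So these residues are a positive multiple of those of $F$ on the orbit of $Y$, and they vanish on the other orbits. Subtracting one such series for each orbit brings $F$ into $\cJ_{\le c-1}$.
\end{proof}

\section{Eisenstein series}\label{sec:eis}

Fix an admissible pair $(L,\xi)$. For an $(L,\xi)$-bundle $\cV$ and a Borel subgroup $B\supset T$ of $L$, let $\operatorname{Red}_B(\cV,\cF)$ be the variety of $B$-reductions of class $\cF$. Define the formal series
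\[
E_\cV^B=\sum_\cF\chi\bigl(\operatorname{Red}_B(\cV,\cF)\bigr)\,[\cF].
\]
The \emph{$B$-expansion} of a function with denominator $D_L$ is its Fourier series in the region where $\im(\alpha^\vee,z)<0$ for all roots $\alpha$ of $B$. Let $B^+=T\sN$ and $B^-$ be the positive and negative Borel subgroups.

\subsection{Whittaker coefficients}

\begin{proposition}\label{prop:whittaker}
For each Whittaker datum there are integers $n_\cV$, almost all zero, such that $\sum n_\cV E_\cV^{B^-}$ is the $B^-$-expansion of $\mathrm{Wh}$. Each $\cV$ with $n_\cV\ne0$ has a reduction of class $\sum\nu_i\otimes p_i$. If $L\ne T$, then $\sum n_\cV=0$.
\end{proposition}

\begin{proof}
The case $L=T$ is immediate, so assume $L\ne T$. Put $\cF_0'=\sum\nu_i\otimes p_i-\xi\otimes\cL$. For a simple root $\alpha$, the line bundle $\alpha(\cF_0')=p-\sum(\alpha,\eta_i)p_i$ embeds in $K_C$, with a zero of order $(\alpha,\eta_i)-1$ at $p_i$. Let $\mathcal N$ be the stack of $B^+$-bundles whose $T$-bundle is identified with $\cF_0'$. Define
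\[
\psi\colon\mathcal N\longrightarrow\bigoplus_{\alpha\text{ simple}}H^1(C,\alpha(\cF_0'))\longrightarrow H^1(C,K_C)=\CC .
\]
For a stack $\mathcal Y$ with a function $\psi$, put $\chi(\mathcal Y,\psi)=\chi(\psi^{-1}(0))-\chi(\psi^{-1}(1))$. Every such function below is homogeneous for the action of $2\varrho^\vee(\CC^*)\subset T$. Its fiberwise Euler characteristic is therefore a constant plus $\chi(\mathcal Y,\psi)$ times the indicator function of $0$. Convolving such functions shows that
\[
\chi(\mathcal Y_1\times\mathcal Y_2,\psi_1+\psi_2)=\chi(\mathcal Y_1,\psi_1)\,\chi(\mathcal Y_2,\psi_2).
\]

Let $\mathcal N_\cV\subset\mathcal N$ be the locus where the induced bundle is $\cV$, and put $n_\cV=\chi(\mathcal N_\cV,\psi)$. The first arrow defining $\psi$ is an iterated fibration in quotients of affine spaces by vector groups. The second is linear and surjective. Hence $\sum n_\cV=\chi(\mathcal N,\psi)=0$.

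The coefficient of $[\cF]$ in $\sum n_\cV E_\cV^{B^-}$ is $\chi(\mathcal Y,\psi)$, where $\mathcal Y$ classifies a point of $\mathcal N$ together with a $B^-$-reduction of class $\cF$. We stratify $\mathcal Y$ by the orbit $\sN wB^-/B^-$ that contains the reduction generically.

\emph{The strata with $w\ne1$.} The group $\sN_w=\sN\cap wB^-w^{-1}$ contains a simple root subgroup. Choose a finite list of points of $C^\circ$ such that each pair in the stratum has relative position $w$ at one of them. Subdivide the stratum according to the first such point, and let $t$ be a coordinate there. Consider the trivializations of the $\sN$-torsor on the formal disc that make the reduction equal to $wB^-$. They form an $\sN_w[[t]]$-torsor over the piece.

Regluing extends this action to the pro-unipotent group $t^{-\varrho^\vee}\sN_w[[t]]\,t^{\varrho^\vee}$. It preserves both $T$-bundles and all relative positions, and it translates $\psi$ by a nontrivial residue character. Divide by a normal subgroup of finite codimension contained in $\sN_w[[t]]$. We obtain an affine-space bundle over the piece on which all fibers of $\psi$ are isomorphic. So these strata contribute zero.

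\emph{The open stratum.} Here the second reduction is the same as a generic trivialization of the $\sN$-torsor. A point of the stratum is thus a finitely supported family of elements of $\sN((t))/\sN[[t]]$, one for each $y\in C$, fixed by the isotropy group at $y$. An element lying in the Iwasawa cell $\sN^-((t))\,t^{-\mu}L[[t]]$ adds $\mu\otimes y$ to the class $\sum\nu_i\otimes p_i$. In suitable frames, $\psi$ is the sum of the local terms
\[
\psi_y(n)=\sum_{\alpha\text{ simple}}\operatorname{Res}\,n_\alpha(t)\,t^{(\alpha,\eta)-1}dt,
\]
where $\eta=\eta_i$ at $p_i$ and $\eta=\varrho^\vee$ on $C^\circ$.

Let $a\in\CC^*$ act by $n(t)\mapsto a^\eta n(at)a^{-\eta}$. This action preserves $\psi_y$ and the cells, and the isotropy group acts through it. So we may restrict to its fixed locus, which is $t^{-\eta}\sN t^\eta\simeq\sN$. Since $t^{-\eta}B^-t^\eta\subset L[[t]]$, the subset $\sN(w)=\sN\cap B^-wB^-$ corresponds to the cell with $\mu=\eta-w\eta$.

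For simple $\alpha$, the union $\sN(w)\cup\sN(ws_\alpha)$ is stable under right multiplication by the root subgroup of $\alpha$, which translates $\psi_y$. Its contribution is therefore zero. As $\sN(1)$ is a point, induction on the length gives $\chi(\sN(w),\psi_y)=\det(w)$.

The point $p_i$ thus contributes the $i$th factor of \eqref{eq:whittaker}. By the Weyl denominator formula, a point of $C^\circ$ contributes $\prod_{\alpha>0}(1-\ee((\alpha^\vee,z)))$. Integration over configurations of points in $C^\circ$ raises this series to the power $\chi(C^\circ)=-1$.
\end{proof}

\subsection{Rationality and top residues}

\begin{proposition}\label{prop:eisenstein}
For each $(L,\xi)$-bundle $\cV$ there is a function $E_\cV$ whose $B$-expansion is $E_\cV^B$ for every $B$. It is invariant under the action \eqref{eq:star}, and it lies in $\sum_M\cW(M,\xi)$, where $M$ runs over the Levi subgroups of $L$ containing $T$. Moreover:
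\begin{enumerate}
\item If $\cV$ is induced from an $(M,\xi)$-bundle $\mathcal U$, then $E_\cV=\sum_{w\in W_L/W_M}w\star E_{\mathcal U}$.
\item The space $\cW(L,\xi)$ is contained in the span of the $E_\cV$.
\item The top residues of the $E_\cV$ with $\cV$ elliptic are linearly independent.
\item If $\xi=0$, the sum of the coordinates of $E_\cV$ is holomorphic at $0$, with value $|W_L|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $c_L$. For $L=T$, the function $E_\cV$ is a single monomial and everything is clear. Transport of structure gives $E_\cV^{wB}=w\star E_\cV^B$, so it suffices to find an invariant function with the correct $B^-$-expansion.

Suppose that $\cV$ is induced from a proper Levi subgroup $M$. The torus $Z(M)^0$ acts on $\cV$, and its fixed locus in $L/B^-$ is a union of flag varieties of $M$ indexed by $W_L/W_M$. Localization gives (1), which supplies $E_\cV$ and proves (4). The top residues of this $E_\cV$ vanish by Lemma~\ref{lem:whittaker}(2).

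Now let $\cV$ be elliptic, and take a reduction of class $\sum\nu_i\otimes p_i$. Put $(\omega_1,\omega_2,\omega_3)=(\varrho^\vee,0,0)$, and subtract a large multiple of $2m_i\varrho^\vee$ from each $\nu_i$. This gives a Whittaker datum. By Lemma~\ref{lem:bundles}(3), all bundles occurring in Proposition~\ref{prop:whittaker} lie in the component of $\cV$, and those other than $\cV$ are not elliptic. The Euler characteristic of the adjoint bundle is constant on this component. Put $\Psi_i^+=\{\alpha\in\Phi_L^+:m_i\mid(\alpha,\eta_i)\}$. Lemmas~\ref{lem:bundles}(2) and~\ref{lem:defect} give
\begin{equation}\label{eq:rigid}
\sum_i|\Psi_i^+|=|\Phi_L^+|-c_L.
\end{equation}

We claim that the $i$th factor of \eqref{eq:whittaker} vanishes to order at most $|\Psi_i^+|$ at $z=\varrho$. Drop the index $i$. Up to a unit, the $\delta_\nu$-component is $\sum\det(w)\,\ee(-(w\eta,z)/m)$, summed over those $w$ for which $\lambda_w=(\eta-w\eta)/m$ lies in $\Lambda$. Applying $\prod_{\alpha\in\Psi^+}\partial_\alpha$ at $\varrho$ gives a nonzero multiple of
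\[
\sum_w\det(w)\,\ee((\lambda_w,\varrho))\prod_{\alpha\in\Psi^+}(\alpha,w\eta).
\]
The function $\delta(y)=\prod_{\alpha\in\Phi_L^+}\sin\pi(\alpha,y)$ satisfies
\[
\det(w)\,\delta(\eta/m+t\eta)=\delta(\eta/m-\lambda_w+tw\eta)=\ee((\lambda_w,\varrho))\,\delta(\eta/m+tw\eta).
\]
Comparing leading terms at $t=0$ shows that every summand equals $\prod_{\Psi^+}(\alpha,\eta)\ne0$. This proves the claim.

By \eqref{eq:rigid}, $\mathrm{Wh}$ therefore has a nonzero top residue. Hence $n_\cV\ne0$, and we can solve the identity of Proposition~\ref{prop:whittaker} for $E_\cV$. The solution has the required form and a nonzero top residue. Assertion (2) now follows from Lemma~\ref{lem:whittaker}(1).

If $\xi=0$, the coordinate sum of each of the three factors in \eqref{eq:whittaker} vanishes on every root hyperplane through $0$. So the coordinate sum of $\mathrm{Wh}$ is holomorphic at $0$ and vanishes there. The coefficients in Proposition~\ref{prop:whittaker} sum to zero, so (4) for $\cV$ follows from the nonelliptic case.

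For (3), grade the monomials by the group $(\Lambda\otimes\Pic C)/(Q_L^\vee\otimes p)$. A unitary character of this group acts on monomials by a translation of $z$ that is integral on the coroots, followed by a constant diagonal operator on $U$. Both operations preserve the condition that all top residues vanish. So if $\sum a_\cV E_\cV$ satisfies this condition, so does each of its graded parts. By Lemma~\ref{lem:bundles}(3), distinct elliptic bundles occupy disjoint sets of degrees. Hence every $a_\cV$ is zero.
\end{proof}

\section{Instantons with a surface operator}\label{sec:instantons}

Let $\cM_\rho(k,\cF)$ classify the $\rho$-framed bundles on $\overline X_0$ of instanton number $k$, together with a reduction along $C$ to the negative Borel subgroup of $G$, with $T$-bundle $\cF$. Define
\[
\cZ_\rho(\tau,z)=\sum_{k,\cF}\chi\bigl(\cM_\rho(k,\cF)\bigr)\,q^k\,[\cF].
\]
For a triple satisfying \eqref{eq:triple}, write $E(L,\xi,\rho)=(E_{\cV_\rho})^\xi$. By \eqref{eq:shift},
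\begin{equation}\label{eq:orbit}
\sT_\lambda w\,E(L,\xi,\rho)=E(wLw^{-1},\,w\xi+\lambda,\,w\rho w^{-1}).
\end{equation}

Every $\rho$ has a conjugate that belongs to such a triple. Indeed, we may assume that $h=\rho(\zeta_s)=\exp2\pi i\xi$. Each element of $\Gamma$ preserves a line in $\CC^2$, and the stabilizer of that line is cyclic and contains $\mu_s$. The image of the element therefore lies in a torus containing $h$, so $\rho(\Gamma)\subset H_\xi$.

Let $L$ be the centralizer in $H_\xi$ of a maximal torus of $C_G(\rho)$, and conjugate inside $H_\xi$ so that $T\subset L$. Then $\cV_\rho$ is an elliptic $(L,\xi)$-bundle and $c_L=c(\rho)$. We call $(L,\xi,\rho)$ an \emph{elliptic triple}.

\begin{proposition}\label{prop:localization}
The series $\cZ_\rho$ converges when $0<\im(\alpha,z)<\im\tau$ for all $\alpha\in\Phi^+$. For any triple satisfying \eqref{eq:triple},
\[
\cZ_\rho=|W_L|^{-1}\,\Theta\bigl(E(L,\xi,\rho)\bigr).
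\]
\end{proposition}

\begin{proof}
Let $\pi\colon\widehat\PP^2\to\PP^1$ be the ruling of the blow-up of $\PP^2$ at the origin, with exceptional curve $C'$. Bundles on $\overline X_0$ are the $\Gamma$-equivariant bundles on $\widehat\PP^2$ on which $\mu_s$ acts trivially over $C'$. We localize with respect to the scalar action of $\CC^*$.

A fixed framed bundle has a unique equivariant structure that is trivial at infinity. Away from $C'$ it is therefore $\pi^*\cV_\rho$. By the Rees construction~\cite[\S1]{Hei}, an equivariant extension across $C'$ amounts to a conjugacy class of cocharacters and a reduction of $\cV_\rho$ to the corresponding parabolic subgroup. An invariant Borel reduction along $C'$ selects one cocharacter $s\xi'\in\Lambda$ in that class. It also refines the parabolic reduction to the Borel subgroup $B_{\xi'}$, whose roots are the roots negative on $\xi'$ and the negative roots orthogonal to $\xi'$.

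Suppose that this $B_{\xi'}$-reduction of $\cV_\rho$ has $T$-bundle $\cF'$. Then the bundle on the surface has a Borel reduction with $T$-bundle $\pi^*\cF'-s\xi'\otimes C'$. Hence $\cF=\cF'+\xi'\otimes\cL$, and
\[
k=\frac{|\deg\cF|^2-|\deg\cF'|^2}{2d}=(\deg\cF,\xi')-\frac d2(\xi',\xi').
\]
So the fixed point has weight $q^k[\cF]=[\cF]^{\xi'}$.

The condition on $\mu_s$ says that $\cF$ descends to $C$. It forces $\exp2\pi i\xi'$ to be conjugate to $h=\rho(\zeta_s)$, so $\xi'\in W\xi+\Lambda$. For $\xi'=\xi$, it says that the reduction takes values in $C_G(h)B_\xi/B_\xi$. This is a disjoint union of flag varieties of $H_\xi$, indexed by $C_G(h)/H_\xi=\operatorname{Stab}_W(h)/W_{H_\xi}$. The contribution of $\xi$ is therefore
\[
|W_{H_\xi}|^{-1}\sum_{w\in\operatorname{Stab}_W(h)}E(H_\xi,\xi,w\rho w^{-1}),
\]
expanded for $B_\xi\cap H_\xi$. This expansion is valid in the stated region. The same argument applies to each $\xi'$ after conjugating $\rho$. Summing and using \eqref{eq:orbit} gives the formula for $L=H_\xi$. The general case follows from Proposition~\ref{prop:eisenstein}(1).
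\end{proof}

\begin{theorem}\label{thm:basis}
For every $\tau$ and $c$, the functions $\cZ_\rho$ with $c(\rho)\le c$ form a basis of $\cJ_{\le c}$.
\end{theorem}

\begin{proof}
Apply Propositions~\ref{prop:localization} and~\ref{prop:eisenstein} to an elliptic triple. This gives $\cZ_\rho\in\cJ_{\le c(\rho)}$.

By Propositions~\ref{prop:span} and~\ref{prop:eisenstein}(1),(2), the space $\cJ$ is spanned by the $\Theta(E_\cV^\xi)$ with $\cV$ an elliptic $(L,\xi)$-bundle. Write $\cV$ as in Lemma~\ref{lem:bundles}(2). It has the same reductions, with the same classes, as the $(L,\xi+\mu)$-bundle $\cV_\rho$. These classes all have degree in $d(\xi+\mu)+\RR\Phi_L$. Since $\mu\perp\Phi_L$, the function $E_\cV^\xi$ is a scalar multiple of $E(L,\xi+\mu,\rho)$. Hence the $\cZ_\rho$ span $\cJ$.

It remains to show that the residues in codimension $c$ of the $\cZ_\rho$ with $c(\rho)=c$ are linearly independent. By \eqref{eq:orbit}, such a $\cZ_\rho$ is a sum, with positive coefficients, of terms $E(L,\xi,\rho')$ for elliptic triples with $\rho'$ conjugate to $\rho$. Suppose that such a term has a nonzero residue along the flat \eqref{eq:flat} of codimension $c$. Then $\RR\Phi_L=\RR\Phi_Y$ and $\xi+v\in V_Y$, and the residue has the single frequency $d(\xi+v)$. So the flat and the frequency determine $(L,\xi)$.

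A linear relation among the residues therefore splits into one relation for each pair $(L,\xi)$. Nonconjugate homomorphisms give nonisomorphic bundles, so Proposition~\ref{prop:eisenstein}(3) shows that the relation is trivial.
\end{proof}

\section{The duality matrix}\label{sec:matrix}

\begin{theorem}\label{thm:surface}
There is a unique matrix $\bS(\tau)$ such that
\[
\ee\Bigl(-\frac{d(z,z)}{2\tau}\Bigr)\,\sF\,\cZ^\vee_\sigma\Bigl(-\frac1\tau,\frac z\tau\Bigr)=\kappa\,(\tau/i)^{r/2}\sum_\rho\bS_{\sigma\rho}(\tau)\,\cZ_\rho(\tau,z)
\]
as meromorphic functions of $z$. It is invertible and satisfies Theorem~\ref{thm:main}\textup{(2)} and \textup{(3)}.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:fourier} and Theorem~\ref{thm:basis} give existence, uniqueness, triangularity, and invertibility of the diagonal blocks. We compute the entries from Fourier coefficients of residues.

\emph{The residues.} Let $Y$ be the flat \eqref{eq:flat}, of codimension $c$, with $u$ and $v$ fixed as $\tau$ varies. A term $E(L,\xi',\rho')$ has a residue along $Y$ only if $\xi=\xi'+v$ lies in $V_Y$. Proposition~\ref{prop:localization} gives, for $\zeta\in V_Y\otimes\CC$,
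\begin{equation}\label{eq:appell}
q^{d(v,v)/2}\,(\res_Y\cZ_\rho)(u+\tau v+\zeta)=\sum_\xi q^{d(\xi,\xi)/2}\,\ee(d(\xi,\zeta))\,R_\xi(\zeta+\tau\xi).
\end{equation}
Here $\xi$ runs over a rational lattice in $V_Y$, and $R_\xi$ is independent of $\tau$. Each $R_\xi$ is an exponential polynomial divided by a product of factors $\sin\pi(\alpha^\vee,u+\zeta)$ with $\alpha\notin\RR\Phi_Y$. Adding $\lambda\in m_1m_2m_3\Lambda$ to $\xi'$ multiplies $E_{\cV_{\rho'}}$ by $\ee(d(\lambda,z))$, so $R_\xi$ is periodic in $\xi$. If $c(\rho)=c$, then the $R_\xi$ are constant functions, by the last part of the proof of Theorem~\ref{thm:basis}.

Choose $\epsilon\in V_Y$ such that $(\alpha,\epsilon)$ is irrational for all roots $\alpha\notin\RR\Phi_Y$. For $F\in\cJ$, let $a_{Y,\nu}(F)$ be the coefficient of $\ee((\nu,\zeta))$ in the Fourier series of $q^{d(v,v)/2}(\res_YF)(u+\tau v+\zeta)$ on $\tau\epsilon+V_Y$.

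\emph{Coefficients of $\cZ_\rho$.} Formula \eqref{eq:appell} gives
\[
a_{Y,\nu}(\cZ_\rho)=\sum_\xi r_\xi\,q^{(\nu,\xi)-d(\xi,\xi)/2},
\]
where $r_\xi$ is the coefficient of frequency $\nu-d\xi$ in the expansion of $R_\xi$ in the direction $\xi+\epsilon$. It is independent of $\tau$. The frequencies $\mu$ of that expansion satisfy $(\mu,\xi+\epsilon)\ge-K|\xi+\epsilon|$ for a constant $K$. This fails for $\mu=\nu-d\xi$ when $\xi$ is large, so the sum is finite. It is zero if $c(\rho)<c$, and it is a constant times $q^{(\nu,\nu)/2d}$ if $c(\rho)=c$.

By Theorem~\ref{thm:basis}, we can therefore choose $|\mathscr R(G)|$ scalar components of the $a_{Y,\nu}$ with the following property. Their matrix on the $\cZ_\rho$ is block triangular, and each diagonal block is a constant invertible matrix times a diagonal matrix of powers of $q$. The entries of its inverse are then Laurent polynomials in a root of $q$.

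\emph{Coefficients of $\cS\cZ^\vee_\sigma$.} Combining \eqref{eq:resS} with \eqref{eq:appell} for $G^\vee$ gives
\[
q^{d(v,v)/2}(\res_Y\cS\cZ_\sigma^\vee)(u+\tau v+\zeta)=\tau^c\,\ee(-d(u,v))\sum_\xi\ee\Bigl(-\frac{d(\zeta-\xi,\zeta-\xi)}{2\tau}\Bigr)\sF R_\xi^\vee\Bigl(\frac{\zeta-\xi}\tau\Bigr).
\]
Unfold the sum in the Fourier integral and substitute $\zeta=\tau y$. Then $a_{Y,\nu}(\cS\cZ_\sigma^\vee)$ becomes a finite combination, with constant coefficients, of the integrals
\begin{equation}\label{eq:mordell}
\tau^r\int_{\epsilon+e^{-i\theta}V_Y}\ee\Bigl(-\frac{d\tau}2(y,y)-\tau(\nu,y)\Bigr)\,\sF R^\vee_\xi(y)\,dy,\qquad\theta=\arg\tau.
\end{equation}
If $c(\sigma)=c$, then $R_\xi^\vee$ is constant. The integral is then Gaussian, and equals a constant times $(\tau/i)^{(r+c)/2}q^{(\nu,\nu)/2d}$. This proves Theorem~\ref{thm:main}(2).

In general, the poles of $R_\xi^\vee$ lie on hyperplanes where some $(\alpha,y)$ is rational. For $\theta$ in a compact subset of $(0,\pi)$, the contour stays a positive distance from them, so $R_\xi^\vee$ grows at most exponentially along it. The integral therefore converges locally uniformly for $2\theta-\pi<\arg\tau<2\theta$. By Stokes' theorem, different values of $\theta$ give the same result where both are allowed. These sectors cover the cut plane. Multiplying by the inverse matrix found above proves Theorem~\ref{thm:main}(3).
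\end{proof}

Corollary~\ref{cor:count} follows, since the diagonal blocks of $\bS$ are invertible and hence square.

\section{Passage to resolutions}\label{sec:conclusion}

\subsection{Removing the surface operator}
The isotropy actions at $p_1,p_2,p_3$ assign to a bundle on $X_0$ a \emph{type} $t\in\prod_i(\Lambda/m_i\Lambda)/W$. Let $\Sigma_t\colon U\to\CC$ be the sum of the coordinates that belong to $t$. We have $H^2(X_0,\RR)=\RR c_1(\cL)$, where $c_1(\cL)=-[C]$ has squared norm $d$. For $z\in V^W_\CC$, let $Z_{\rho,t}(\tau,z)$ be the part of $Z^G_\rho(X_0;\tau,z\otimes c_1(\cL))$ contributed by bundles of type $t$.

\begin{lemma}\label{lem:remove}
The function $\Sigma_t\cZ_\rho$ is holomorphic near $V^W_\CC$, and its restriction to $V^W_\CC$ is $|W|\,Z_{\rho,t}$. In particular, $Z_{\rho,t}$ converges for $\im\tau>0$.
\end{lemma}

\begin{proof}
The function is $W$-invariant and has at most simple poles, so it has no poles on the mirrors through $0$. It is jointly holomorphic in $(\tau,z)$ near $V^W_\CC$ and periodic in $\tau$. By Fubini's theorem, its coefficient of $q^k$ is the Euler integral of $\Sigma_tE_{\mathcal E|_C}$ over the framed bundles $\mathcal E$ of instanton number $k$. The integrand is zero unless $\mathcal E$ has type $t$. In that case, Proposition~\ref{prop:eisenstein}(4) shows that it restricts to $|W|\,\ee((c_1(\mathcal E)\cdot C,z))$ on $V_\CC^W$.
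\end{proof}

\subsection{Local factors}
Let $X'$ be one of the following: $X_0$, a resolution, or $[\CC^2/\Gamma]$ with $\Gamma$ cyclic. Let $X$ be a resolution dominating its coarse space, and let $y$ run over the points at which the two differ. Let $\Pi_y$ be the positive definite lattice spanned by the curves above $y$. Then $\Pi_y^*/\Pi_y$ is the character group of the isotropy group at $y$. For $\nu\in\Lambda\otimes(\Pi_y^*/\Pi_y)$ and $x_y\in V^W_\CC\otimes\Pi_y$, put
\[
\vartheta_{y,\nu}(\tau,x_y)=\sum_{\gamma\in\Lambda\otimes\Pi_y^*,\ \gamma\equiv\nu}q^{(\gamma,\gamma)/2}\,\ee((\gamma,x_y)).
\]
This depends only on the $W$-orbit of $\nu$. The next proof adapts~\cite[Example~2.4.2]{Kap}, where the method is credited to Nakajima.

\begin{lemma}\label{lem:local}
The series $Z^G_\rho(X)$ is obtained from $Z^G_\rho(X')$ by giving each bundle with isotropy types $(\nu_y)$ the additional weight $\prod_y\vartheta_{y,\nu_y}$.
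\end{lemma}

\begin{proof}
Restrict a framed bundle on $X$ to the complement of these curves, and extend it over the points $y$ of $X'$. This map of moduli spaces is constructible, because the extension over the generic point of a family spreads out. Framed bundles have no automorphisms, so the fiber over $\mathcal E$ is the set of extensions of $\mathcal E$ across the curves.

Over an \'etale neighborhood of $y$ in the coarse space, $\mathcal E$ is induced from a homomorphism of the isotropy group to $T$. So $T$ acts on $\mathcal E$ there. By gluing, one copy of $T$ for each $y$ acts constructibly on the fiber, preserving characteristic classes. An extension is fixed exactly when the local reductions to $T=C_G(T)$ extend.

The extensions of the local $T$-bundle are classified by their Chern classes $\gamma\equiv\nu_y$. The link of $y$ is a rational homology sphere, so the characteristic classes change by local terms: $k$ increases by $(\gamma,\gamma)/2$, and $c_1$ changes by the projection of $\gamma$. Fubini's theorem completes the proof.
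\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only convergence and (1) remain. Let $X_1$ be the minimal resolution of the coarse space of $X_0$, with $\ell_i$ curves above $p_i$. Then $\ell=1+\sum\ell_i$. Write $x=z\otimes c_1(\cL)+\sum x_i$, so that $(x,x)=d(z,z)+\sum(x_i,x_i)$.

Identify $\Pi_{p_i}^*/\Pi_{p_i}$ with $\ZZ/m_i$ through the class $g$ of the fiber of $X_0$ at $p_i$. Let $\vartheta_i\colon U_i\to\CC$ be the functional $\delta_\nu\mapsto\vartheta_{p_i,\nu}(\tau,x_i)$. Lemmas~\ref{lem:remove} and~\ref{lem:local} give convergence for $X_1$, together with
\begin{equation}\label{eq:X1}
Z^G_\rho(X_1;\tau,x)=|W|^{-1}\bigl((\vartheta_1\otimes\vartheta_2\otimes\vartheta_3)\cZ_\rho\bigr)(\tau,z).
\end{equation}
The curve $C$ has local class $-b_ig$, and it meets the fiber with multiplicity $1/m_i$. The strict transforms of the two curves have integral intersection number. Hence $(g,-b_ig)\equiv1/m_i$, that is, $(g,g)\equiv-b_i'/m_i\pmod\ZZ$. The lattice $\Lambda^*\otimes\Pi_{p_i}$ has covolume $\kappa^{-\ell_i}m_i^{r/2}$ and dual $\Lambda\otimes\Pi_{p_i}^*$. Poisson summation therefore gives
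\begin{equation}\label{eq:poisson}
\vartheta_i^\vee(-1/\tau,x_i/\tau)=\bigl(\kappa(\tau/i)^{r/2}\bigr)^{\ell_i}\,\ee\bigl((x_i,x_i)/2\tau\bigr)\ \vartheta_i(\tau,x_i)\circ\sF_i.
\end{equation}
Theorem~\ref{thm:surface}, \eqref{eq:X1} and \eqref{eq:poisson} prove (1) for $X_1$.

By Lemma~\ref{lem:local}, blowing up a point multiplies every $Z_\rho^G$ by the theta series of $\Lambda$. This series satisfies \eqref{eq:poisson} with $\ell_i=m_i=1$, so convergence and (1) pass to blow-ups. If $\Gamma$ is not cyclic, then $X_1$ is the minimal resolution of $\CC^2/\Gamma$~\cite{Bri}, and the proof is complete.

Suppose that $\Gamma$ is cyclic. A $\CC^*$-fixed framed bundle on $[\PP^2/\Gamma]$ is flat off the origin, hence flat. So Lemma~\ref{lem:local} expresses each $Z_\rho^G(X)$ as a theta series, which converges. Some iterated blow-up of $X$ is an iterated blow-up of $X_1$. Cancelling the theta factors gives (1) for $X$.
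\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quiver}]
Stratify the torsion-free sheaves by their double duals. The fibers are the Quot schemes of finite-length quotients of a rank $n$ bundle on $X$. Their Euler characteristics have generating series $\prod_{j\ge1}(1-q^j)^{-n\chi(X)}$, and $\chi(X)=\ell+1$. Thus $Z_\rho^{\mathrm{qv}}=Z_\rho^G/\eta(\tau)^{n(\ell+1)}$, where $\eta$ is the Dedekind function. Now use $\kappa=1$ and $\eta(-1/\tau)=(\tau/i)^{1/2}\eta(\tau)$.
\end{proof}

\section{Example: the binary icosahedral group}\label{sec:example}

Let $\Gamma=2I$, let $X$ be the $E_8$ surface, and take $G=\mathrm{SL}_2$ with $(\alpha^\vee,\alpha^\vee)=2$. Then $s=2$, $(m_1,m_2,m_3)=(2,3,5)$ and $d=1/30$. The set $\mathscr R(G)$ consists of the trivial class, the defining representation $\rho_1$, and its Galois conjugate $\rho_2$. Their images form $\mathscr R(\mathrm{PGL}_2)$.

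Let $\chi_a(j)$ be the Euler characteristic of the space of subbundles $\cO(-j)\subset\cV_{\rho_a}$. Dividing the Molien series of $\rho_a$ by that of the trivial representation gives the series $f_a(t)=\sum_j\chi_a(j)t^j$:
\[
f_1=\frac{t+t^{11}+t^{19}+t^{29}}{1+t^{30}},\qquad f_2=\frac{t^7+t^{13}+t^{17}+t^{23}}{1+t^{30}}.
\]
Let $\omega$ be the fundamental weight of the trivalent node of $E_8$. The fixed points found in Section~\ref{sec:instantons}, together with Lemma~\ref{lem:local}, give
\[
Z_1^G=\sum_{\gamma\in E_8}q^{(\gamma,\gamma)},\qquad Z_{\rho_a}^G=\sum_{\gamma\in E_8}\ \sum_{0<j<2(\gamma,\omega)}\chi_a(j)\,q^{(\gamma,\gamma)-j^2/120}.
\]
The leading term of $Z_{\rho_1}^G$ is $(5+3+2-1)\,q^{119/120}$, coming from $j=11,19,29,59$. This agrees with the description in~\cite{KN} of that moduli space as an $E_8$ surface, whose Euler characteristic is $9$.

Comparing constant terms and residues in Theorem~\ref{thm:surface} gives
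\[
\bS=\begin{pmatrix}1&0&0\\ M_1&-\varsigma\sin\frac\pi5&-\varsigma\sin\frac{2\pi}5\\[2pt] M_2&-\varsigma\sin\frac{2\pi}5&\varsigma\sin\frac\pi5\end{pmatrix},\qquad\varsigma=2\sqrt{\frac\tau{5i}},
\]
where
\[
M_a(\tau)=\sqrt{\frac\tau{240\,i}}\int_\RR e^{\pi i\tau y^2/60}f_a(e^{-\pi y/30})\,dy.
\]
Both integrals are positive on the positive imaginary axis, so $\bS$ is not block diagonal. The periodic functions $\chi_a$ and the matrix of sines are those that Lawrence and Zagier~\cite{LZ} found in the quantum invariants of the Poincar\'e sphere $S^3/2I$.

\end{document}
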